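\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{Question}{Question}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Complex Gaussian martingales with arbitrary covariance]{Uniform convergence for complex Gaussian $[0,1]$-martingales with arbitrary covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Beyond the reach of second moments, the known convergence theorems for complex multiplicative martingales require spatial independence or a logarithmic covariance. We remove these requirements in the Gaussian case. Whatever the covariance and the reference measure, convergence of the positive martingale forces the uniform convergence of its complex versions, once a set of arbitrarily small measure is discarded. If modulus and phase are independent, this holds in the whole eye-shaped domain found on trees by Derrida, Evans and Speer, with the H\"older exponents of the log-normal cascade, and this domain is optimal. If they are correlated, the eye is no longer valid: the largest domain common to all covariances has cusps of order $3/2$. It follows that, on sets of almost full measure, every subcritical Gaussian multiplicative chaos is analytic in its parameter $\gamma$ and has moments of all orders $p<\gamma_c^2/\gamma^2$.
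\end{abstract}

\maketitle

\section{Introduction}

\subsection{Foreword about multiplicative martingales}
Kahane's $T$-martingales \cite{K85,K87} give a common setting to Mandelbrot's models of intermittency \cite{M72,M74}. They are sequences $(Q_n)$ of random functions on a space $T$ such that $(Q_n(t))$ is a nonnegative martingale of mean $1$ for each $t$. They act on a measure $\lambda$ through the limit of $Q_n\lambda$. To produce multifractal functions that are not monotone, Barral, Jin and Mandelbrot \cite{BJM1} let $Q_n$ be complex, took $T=[0,1]$, and asked under which general condition
\[
F_n(t)=\int_0^tQ_n\dd\lambda
\]
converges uniformly to a nontrivial limit. They treated products of independent factors whose restrictions to distant $b$-adic intervals are independent; this is their property (P3). For these, they proved convergence when a scaling function $\varphi$ is positive at some $p\in(1,2]$. The limit is then H\"older continuous with any exponent less than $\varphi(p)/p$.

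The model case is the $b$-adic cascade with weights proportional to $e^{\alpha g+i\beta\tilde g}$, where $g$ and $\tilde g$ are centered Gaussian variables of variance $2\log b$. With this normalization the positive cascade degenerates at $|\alpha|=1$, and
\begin{equation}\label{phi0}
\varphi(p)=(p-1)(1-p\alpha^2-p'\beta^2),\qquad p'=\frac p{p-1}.
\end{equation}
Convergence therefore holds in
\[
\mathcal E=\{(\alpha,\beta):\ p\alpha^2+p'\beta^2<1\text{ for some }p\in(1,2]\}.
\]
This eye-shaped domain is the interior of the convex hull of the points $(\pm1,0)$ and the disc $\alpha^2+\beta^2\le1/2$. It first appeared in the work of Derrida, Evans and Speer \cite{DES}.

\subsection{Motivations and known methods}
The domain $\mathcal E$ has since been found for cascades and branching random walks \cite{Big92,BJM2}, and for log-correlated fields on $\mathbb R^d$. For the latter, the case of independent modulus and phase is studied in \cite{LRV,Lac22}, and the case of a complex parameter in \cite{AJKS,JSW,JSV,Lac22}. See also \cite{Lac24} for the phase boundaries and \cite{Jego} for derivatives in the parameter. These works exploit a tree, a decomposition of the field into scales, or the logarithmic form of the covariance.

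The positive Gaussian theory needs none of this. Kahane \cite{K85} and Shamov \cite{Sha} developed it without reference to any geometry, and it covers singular reference measures and path spaces, for example. To our knowledge, the only complex result available in that generality is the computation of the second moment. That computation needs an energy hypothesis and never reaches beyond a disc.

\subsection{Complex martingales without spatial independence}
We address two questions.

\begin{Question}
For an arbitrary Gaussian $[0,1]$-martingale, does convergence in the positive case imply uniform convergence in the complex case?
\end{Question}

\begin{Question}
If it does, what is the domain of convergence common to all covariances? Is it $\mathcal E$?
\end{Question}

The first answer is yes, after the removal of a set of arbitrarily small measure (Theorem~\ref{main}). This removal cannot be avoided in general, and it is not needed for stationary fields. The second answer depends on the correlation $\varrho$ between modulus and phase (Theorem~\ref{phase}). For $\varrho=0$ the domain is $\mathcal E$, up to its boundary, and the theorem of \cite{BJM1} holds with the function \eqref{phi0} and without (P3). For $\varrho\ne0$ the domain is strictly smaller than $\mathcal E$. It still contains the segment $(-1,1)\times\{0\}$, but its width at distance $h$ from the tips is of order $h^{3/2}$ instead of $h$.

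The proof has two parts. The first compares the $L^p$ norm of a complex martingale with that of a positive one. It is a form of the complex hypercontractivity of Weissler \cite{Wei}, Epperson \cite{Epp} and Lieb \cite{Lieb}, and we prove it by an interpolation in the spirit of \cite{K85,Jan}. The second and main part upgrades uniform integrability of the positive martingale to an optimal range of moments. It is a bootstrap whose Gaussian input is a convexity inequality of Chen \cite{Chen23}. For directed polymers, a passage from $L^1$ to $L^p$ was obtained by Junk \cite{Junk} from the Markov structure of that model.

Section~\ref{sec2} states the results and gives examples. Section~\ref{sec3} proves Theorem~\ref{main}, and Section~\ref{sec4} proves the remaining statements.

\subsection{Definitions}
For $p>1$ we write $p'=p/(p-1)$. For a random variable $Y$ and any real $m\neq0$, negative values included, we set $\|Y\|_m=(\E|Y|^m)^{1/m}$. For a complex random variable $V$ and $p>1$ we set
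\[
[V]_p=(p-1)\,\E(\Re V)^2+\E(\Im V)^2 .
\]
All sets and functions are measurable. The letter $C$ denotes a constant that may change from line to line and never depends on $n$.

\section{Complex Gaussian $[0,1]$-martingales}\label{sec2}

\subsection{Definition}
Let $(T,\lambda)$ be a probability space. A \emph{Gaussian field} on $T$ is a jointly measurable version of $\Xi(t)=\sum_ja_j(t)g_j$. Here the $g_j$ are independent standard real Gaussian variables, and the $a_j$ are complex functions with $\sup_t\sum_j|a_j(t)|^2<\infty$. The field is \emph{real} if the $a_j$ are real. For bounded $f$ we put
\[
Q[\Xi](t)=\exp\Big(\Xi(t)-\tfrac12\E\big(\Xi(t)^2\big)\Big),\qquad Z[\Xi](f)=\int_Tf\,Q[\Xi]\dd\lambda ,
\]
and $Z[\Xi](A)=Z[\Xi](\one_A)$ for $A\subset T$.

A \emph{Gaussian sequence} $(\Xi_n)_{n\ge1}$ is the sequence of partial sums of independent Gaussian fields. Then $(Q[\Xi_n])_{n\ge1}$ is a $T$-martingale. It has properties (P1) and (P2) of \cite{BJM1}, and nothing is assumed about its spatial dependence.

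A real Gaussian sequence $(R_n)$ is \emph{subcritical} if, for every $\gamma\in(0,1)$, the positive martingale $Z[\gamma R_n](T)$ is uniformly integrable. In Kahane's terminology, $\lambda$ is regular for each of these chaoses. So the critical parameter $\gamma_c$ is at least $1$.

Finally, let $p>1$ and let $\Xi$ and $R$ be Gaussian fields, with $R$ real. We write $\Xi\preceq_pR$ if
\begin{equation}\label{dom}
\Big[\sum_jc_j\Xi(t_j)\Big]_p\le\Big[\sum_jc_jR(t_j)\Big]_p
\end{equation}
for all finite families of points $t_j\in T$ and coefficients $c_j\in\mathbb C$. This condition involves covariances only. It is checked in the examples below.

\subsection{Convergence theorem for $(F_n)_{n\ge1}$}

\begin{theorem}\label{main}
Let $(R_n)$ be a subcritical real Gaussian sequence and let $\varepsilon>0$. There is a set $G\subset T$ with $\lambda(G)\ge1-\varepsilon$ for which the following holds. Let $p>1$ and $\gamma>0$ satisfy
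\[
\varphi(p):=(p-1)(1-p\gamma^2)>0,
\]
and let $(\Xi_n)$ be any Gaussian sequence with $\Xi_n\preceq_p\gamma R_n$ for all $n$.
\begin{enumerate}
\item For every $\zeta\in(0,\varphi(p))$ there is a constant $C$, not depending on $(\Xi_n)$, such that
\begin{equation}\label{est}
\sup_n\E\big|Z[\Xi_n](f)\big|^p\le C\Big(\int|f|^{p/(1+\zeta)}\dd\lambda\Big)^{1+\zeta}
\end{equation}
for all bounded $f$ vanishing outside $G$. In particular, $Z[\Xi_n](f)$ converges almost surely and in $L^p$.
\item Suppose that $T=[0,1]$ and that $\lambda$ has no atom. Then the functions $F_n(t)=Z[\Xi_n](G\cap[0,t])$ converge uniformly, almost surely and in $L^p$ norm, to a function $F$ with $\E F(t)=\lambda(G\cap[0,t])$. For every $\eta\in(0,\varphi(p)/p)$ there is $H\in L^p$ such that
\[
|F(t)-F(s)|\le H\,\lambda([s,t])^\eta\qquad(0\le s\le t\le1).
\]
\item Suppose that $T=[0,1]$, that $\lambda$ is the Lebesgue measure, and that the covariance of each $R_n$ is a function of $t-s$. Then one can take $G=[0,1]$.
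\end{enumerate}
\end{theorem}

\begin{remark}
(1) The choice $\Xi_n=\gamma R_n$ shows that every subcritical chaos has, on $G$, moments of all orders $p<\gamma^{-2}$. This is the exact range for the log-normal cascade \cite{KP}. So no covariance is worse than that of a tree. For $p=2$ the statement is an energy bound with the exponent $1/2$ familiar from \cite{K85}; compare the polynomial bounds on the covariance in \cite{Sha}.

(2) The hypothesis is necessary. Indeed, suppose that $Z[\gamma R_n](G)$ converges in $L^1$ for sets $G$ of measure arbitrarily close to $1$. Then $Z[\gamma R_n](T)$ is uniformly integrable.

(3) The set $G$ is needed. On $[0,1]$ with the Lebesgue measure, let $R_n=\sum_{j\le n}jg_j\one_{(2^{-j},2^{1-j}]}$. Every real multiple of $(R_n)$ is subcritical. Yet for $\beta\neq0$ the $n$th increment of $Z[i\beta R_n]([0,1])$ has modulus at least $2^{-n}(e^{\beta^2n^2/2}-1)$.
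\end{remark}

\subsection{Phase diagram}
Let $(R_n)$ be a real Gaussian sequence and $(\widetilde R_n)$ an independent copy. For $\alpha,\beta\in\mathbb R$ and $\varrho\in[-1,1]$, consider
\begin{equation}\label{family}
\Xi_n=\alpha R_n+i\beta\big(\varrho R_n+\sqrt{1-\varrho^2}\,\widetilde R_n\big).
\end{equation}
For $\varrho=0$, modulus and phase are independent. For $\varrho=1$ we have $\Xi_n=zR_n$ with $z=\alpha+i\beta$. Define
\[
\Delta_p=p\alpha^2+p'\beta^2+(2-p)\sqrt{pp'}\,|\varrho\alpha\beta|,\qquad
\mathcal D_\varrho=\{(\alpha,\beta):\Delta_p<1\text{ for some }p\in(1,2]\}.
\]
We have $\mathcal D_0=\mathcal E$. Each $\mathcal D_\varrho$ is open and star-shaped, and contains the disc $\alpha^2+\beta^2<1/2$ and the segment $(-1,1)\times\{0\}$. We view $\mathcal D_1$ as a subset of $\mathbb C$.

\begin{theorem}\label{phase}
\begin{enumerate}
\item Let $(R_n)$ be subcritical and let $G$ be given by Theorem~\ref{main}. If $p\in(1,2]$ and $\Delta_p<1$, the conclusions of that theorem hold for the sequence \eqref{family}, with $\varphi(p)=(p-1)(1-\Delta_p)$.
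\item In the same setting, let $f$ be bounded and vanish outside $G$. With probability $1$, the functions $z\mapsto Z[zR_n](f)$ converge locally uniformly on $\mathcal D_1$ to a holomorphic function. If $T=[0,1]$ and $\lambda$ has no atom, then with probability $1$ the functions $(z,t)\mapsto Z[zR_n](G\cap[0,t])$ converge locally uniformly on $\mathcal D_1\times[0,1]$.
\item Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\beta\ne0$ and $(\alpha,\beta)\notin\overline{\mathcal E}$;
\item[(b)] $h:=1-|\alpha|\in(0,1/100]$ and $|\varrho\beta|\ge6h^{3/2}$.
\end{itemize}
Then there is a subcritical sequence $(R_n)$ on $[0,1]$ with the Lebesgue measure, with nonnegative covariances, such that the sequence \eqref{family} satisfies $\sup_n\E|Z[\Xi_n](A)|=\infty$ for every set $A$ of positive measure.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) For $\beta=0$ and $|\alpha|>1$ the log-normal cascade is degenerate \cite{KP}. Hence, for $\varrho=0$, $\mathcal E$ is the largest open set in which convergence to a nontrivial limit in $L^1$ holds for every covariance.

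(2) Let $h=1-|\alpha|\in(0,1)$ and $p=1+h$. If $|\beta|\le h/2$ and $|\varrho\beta|\le h^{3/2}/2$, then
\[
\Delta_p\le(1-h)+(1+h)h/4+h/2<1.
\]
So for fixed $\varrho\ne0$ and small $h$, the half-width of the common domain lies between $h^{3/2}/(2|\varrho|)$ and $6h^{3/2}/|\varrho|$. For log-correlated fields it is $h$ when $\varrho=1$ \cite{JSW,Lac22}. That larger domain is therefore special to their geometry.

(3) We do not determine the exact common domain for $\varrho\neq0$. Nor do we treat boundary points or non-Gaussian weights.
\end{remark}

\subsection{Examples}

\subsubsection*{Two unrelated covariances}
Let $\Xi_n=X_n+iY_n$ be any Gaussian sequence. Denote the covariances of its real and imaginary parts by $K_n^X$ and $K_n^Y$, and let $p\in(1,2]$. Write $\sum c_jX_n(t_j)=x_1+iy_1$ and $\sum c_jY_n(t_j)=x_2+iy_2$. The left-hand side of \eqref{dom} is then
\[
(p-1)\E(x_1-y_2)^2+\E(y_1+x_2)^2 .
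\]
If $X_n$ and $Y_n$ are independent, this is at most $[x_1+iy_1]_p+[x_2+iy_2]_p/(p-1)$. Theorem~\ref{main} therefore applies, with $\gamma^2=1/(cp)$, as soon as the real sequence with covariances
\[
c\,(pK^X_n+p'K^Y_n)
\]
is subcritical for some $c>1$. This condition takes the place of the condition $\varphi(p)>0$ of \cite{BJM1}.

For an arbitrary dependence between $X_n$ and $Y_n$, use $(u+v)^2\le qu^2+q'v^2$. The same conclusion then holds with $c\,(pqK^X_n+p'q'K^Y_n)$, for any $q>1$.

\subsubsection*{Zeros of partition functions}
The estimates behind Theorem~\ref{main} do not use the martingale property. They also give the following.

\begin{corollary}\label{zeros}
Let $T_n$ be finite abelian groups with their uniform measures. Let $R_n$ be a real Gaussian field on $T_n$ with translation invariant covariance. Suppose that $Z[\gamma R_n](T_n)\to1$ in $L^1$ for every $\gamma\in(0,1)$. Then $Z[zR_n](T_n)\to1$ in probability, uniformly on every compact subset of $\mathcal D_1$. In particular, such a subset contains no zero with probability tending to $1$.
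\end{corollary}

Consider the pure $k$-spin Hamiltonian on $\{-1,1\}^n$, $k\ge3$, multiplied by its critical inverse temperature. By \cite{Chen19} it satisfies the hypothesis. Its zeros therefore stay away from the whole open high temperature interval. A zero-free region covering the second moment regime was obtained in \cite{BHLLR}.

\section{Proof of Theorem~\ref{main}}\label{sec3}

The theorem rests on two propositions, whose proofs close the section.

\begin{proposition}\label{comp}
Let $p>1$. If $\Xi\preceq_pR$, then $\|Z[\Xi](f)\|_p\le\|Z[R](f)\|_p$ for every bounded $f$.
\end{proposition}

\begin{proposition}\label{mom}
Let $R_n$ be real Gaussian fields on probability spaces $(T_n,\lambda_n)$, not necessarily related to one another. Suppose that $(Z[\theta R_n](T_n))_n$ is uniformly integrable for every $\theta\in(0,1)$. Let $p>1$ and $\gamma>0$ satisfy $p\gamma^2<1$, and let $\varepsilon>0$. Then there are $L<\infty$ and sets $G_n$ with $\lambda_n(G_n)\ge1-\varepsilon$ such that
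\[
\E\big(Q[\gamma R_n](t)\,Z[\gamma R_n](G_n)^{p-1}\big)\le L\qquad(n\ge1,\ t\in G_n).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
We first show that the sets in Proposition~\ref{mom} can be replaced by a single set. Fix $r>1$ and $\theta>0$ with $r\theta^2<1$, and fix $\delta>0$. Let $G_n$ and $L$ be given by the proposition for $(r,\theta,\delta)$. For bounded $f\ge0$, H\"older's inequality gives
\[
\E\,Z[\theta R_n](f\one_{G_n})^r\le\E\Big(Z[\theta R_n](f^r\one_{G_n})\,Z[\theta R_n](G_n)^{r-1}\Big)\le L\int f^r\dd\lambda .
\]
By the martingale property, the same bound holds for $\E\,Z[\theta R_k](f\one_{G_n})^r$ when $k\le n$.

Along a subsequence, $\one_{G_n}$ converges weakly in $L^2(\lambda)$ to a function $g$ with $0\le g\le1$ and $\int g\dd\lambda\ge1-\delta$. Almost surely $Q[\theta R_k]\in L^2(\lambda)$. So Fatou's lemma gives $\E\,Z[\theta R_k](fg)^r\le L\int f^r\dd\lambda$ for all $k$. The set $\{g\ge1/2\}$ has measure at least $1-2\delta$.

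Now intersect these sets over all rational pairs $(r,\theta)$ with $r\theta^2<1$, choosing values of $\delta$ whose sum is $\varepsilon/2$. We obtain a set $G$ with $\lambda(G)\ge1-\varepsilon$ such that, for each of these pairs,
\begin{equation}\label{real}
\sup_n\|Z[\theta R_n](f)\|_r\le C_{r,\theta}\,\|f\|_{L^r(\lambda)}
\end{equation}
for all bounded $f\ge0$ vanishing outside $G$.

Let $p$, $\gamma$ and $\zeta$ be as in the statement, and put $r_0=p/(1+\zeta)\in(1,p)$. The inequality $\zeta<\varphi(p)$ is equivalent to $(p-1)\gamma^2/(r_0-1)<1/r_0$. We can thus choose rational numbers $r\in(1,r_0]$ and $\theta>\gamma$ with
\[
\frac{(p-1)\gamma^2}{r-1}\le\theta^2<\frac1r .
\]
By Mehler's formula, $Z[\gamma R_n](|f|)$ is the image of $Z[\theta R_n](|f|)$ under the Ornstein--Uhlenbeck operator with correlation $\gamma/\theta$. Since $(\gamma/\theta)^2\le(r-1)/(p-1)$, this operator is a contraction from $L^r$ to $L^p$ by Nelson's theorem \cite{Nel}. Combining this with Proposition~\ref{comp} and \eqref{real}, we get
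\[
\|Z[\Xi_n](f)\|_p\le\|Z[\gamma R_n](|f|)\|_p\le\|Z[\theta R_n](|f|)\|_r\le C\|f\|_{L^r(\lambda)}\le C\|f\|_{L^{r_0}(\lambda)} .
\]
This is \eqref{est}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Let $\Lambda(t)=\lambda([0,t])$ and $\Phi_n(u)=Z[\Xi_n](G\cap\{\Lambda\le u\})$ for $u\in[0,1]$. The functions $\Phi_n$ are continuous, they vanish at $0$, and $F_n=\Phi_n\circ\Lambda$. Choose $\zeta\in(p\eta,\varphi(p))$. By \eqref{est},
\[
\E|\Phi_n(u)-\Phi_n(v)|^p\le C|u-v|^{1+\zeta}.
\]
By Kolmogorov's criterion, the $\eta$-H\"older seminorm $H_n$ of $\Phi_n$ is bounded in $L^p$. It is a submartingale, being a countable supremum of moduli of martingales. So Doob's inequality gives
\begin{equation}\label{H}
\E\sup_nH_n^p\le C .
\end{equation}
The sequence $(\Phi_n)$ is therefore almost surely equicontinuous. It converges almost surely at rational points by part (1), and hence uniformly. Convergence in $L^p$ norm follows from \eqref{H} by dominated convergence. This gives the value of $\E F(t)$, and the H\"older bound holds with $H=\sup_nH_n$.
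\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
It suffices to extend \eqref{real} to all bounded $f\ge0$ on $[0,1]$. Take $G$ as above with $\lambda(G)\ge1/2$. By stationarity, \eqref{real} holds with the same constant for the functions $f\one_{G+y}$. Since $f=\lambda(G)^{-1}\int_{-1}^1f\one_{G+y}\dd y$, Minkowski's inequality gives \eqref{real} for $f$, with the constant multiplied by $4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{comp}]
Let $t_1,t_2,\dots$ be sampled independently from $\lambda$. The averages $N^{-1}\sum_{j\le N}f(t_j)Q[\Xi](t_j)$ converge to $Z[\Xi](f)$ in $L^p$, and the same holds for $R$. It is thus enough to compare finite sums $\sum c_jQ[\Xi](t_j)$ and $\sum c_jQ[R](t_j)$.

Apply \eqref{dom} to $(c_j)$ and to $(ic_j)$ and add the two inequalities. This shows that $\Xi\preceq_2R$. As $[V]_q$ is affine in $q$, we get $\Xi\preceq_qR$ for all $q$ between $p$ and $2$.

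Let $\Psi(w)=(|w|^2+\delta)^{p/2}$ with $\delta>0$. Write $w=|w|e^{i\vartheta}$. The Hessian of $\Psi$ at $w$, evaluated at $V\in\mathbb C$, is
\begin{equation}\label{hess}
D^2\Psi(w)(V,V)=p(|w|^2+\delta)^{p/2-1}\Big((q_w-1)\big(\Re(e^{-i\vartheta}V)\big)^2+\big(\Im(e^{-i\vartheta}V)\big)^2\Big),
\end{equation}
where $q_w=2+(p-2)|w|^2/(|w|^2+\delta)$ lies between $p$ and $2$.

Let $(R^u)_{u\ge0}$ and $(\Xi^v)_{v\ge0}$ be independent Brownian motions whose values at time $1$ are distributed as $(R(t_j))_j$ and $(\Xi(t_j))_j$. Set
\[
w_j=c_j\,Q[R^u](t_j)\,Q[\Xi^v](t_j),\qquad w=\sum_jw_j,\qquad J(u,v)=\E\,\Psi(w).
\]
The sum $w$ is a martingale in each of $u$ and $v$. Let $R^*$ and $\Xi^*$ be copies of $R$ and $\Xi$ independent of everything else. It\^o's formula gives the continuous partial derivatives
\begin{align*}
\partial_uJ&=\tfrac12\E\,D^2\Psi(w)\Big(\sum w_jR^*(t_j),\sum w_jR^*(t_j)\Big),\\
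\partial_vJ&=\tfrac12\E\,D^2\Psi(w)\Big(\sum w_j\Xi^*(t_j),\sum w_j\Xi^*(t_j)\Big).
\end{align*}
Condition on the $w_j$, use \eqref{hess}, and apply $\Xi\preceq_{q_w}R$ with the coefficients $e^{-i\vartheta}w_j$. This yields $\partial_vJ\le\partial_uJ$. Hence $u\mapsto J(u,1-u)$ is nondecreasing, and $J(0,1)\le J(1,0)$. Let $\delta\to0$ to conclude.
\end{proof}

The proof of Proposition~\ref{mom} uses the following lemma. H\"older's inequality says that $m\log\|Y\|_m$ is convex in $m$ for any positive random variable $Y$. For a Gaussian chaos, the factor $m$ can be dropped. This is the convexity theorem of Chen \cite{Chen23}, and we recall its short proof; see also \cite{AC} for the method.

\begin{lemma}\label{chen}
Let $R$ be a real Gaussian field, let $\lambda(S)>0$, and put $Y=Z[R](S)$. If $m_0$, $m_1$ and $m=(1-\tau)m_0+\tau m_1$ are nonzero real numbers, with $\tau\in[0,1]$, then
\[
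\|Y\|_m\le\|Y\|_{m_0}^{1-\tau}\,\|Y\|_{m_1}^{\tau}.
\]
\end{lemma}

\begin{proof}
Approximate $Y$ by empirical averages of $\lambda(S)Q[R]$ over points sampled from $\lambda(\,\cdot\mid S)$. By Jensen's inequality these averages have bounded moments of every order, positive or negative. Along a subsequence, their three moments of orders $m_0,m,m_1$, conditional on the sample, therefore converge almost surely to those of $Y$. So we may assume that $Y=e^{U(B_1)}$, where $B$ is a finite-dimensional Brownian motion and $U$ is the logarithm of a finite positive combination of exponentials of linear forms. The function $U$ is convex and Lipschitz.

The formula of Bou\'e--Dupuis and Borell \cite{BD,Bor} states that, for Lipschitz $U$,
\[
\log\E e^{U(B_1)}=\sup_v\E\Big(U\Big(B_1+\int_0^1v_s\dd s\Big)-\frac12\int_0^1|v_s|^2\dd s\Big),
\]
where $v$ ranges over adapted square integrable drifts. Applying it to $mU$ gives
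\[
\log\|Y\|_m=
\begin{cases}
\displaystyle\sup_v\E\Big(U\Big(B_1+m\int_0^1v\Big)-\frac m2\int_0^1|v|^2\Big),&m>0,\\[8pt]
\displaystyle\inf_v\E\Big(U\Big(B_1+\int_0^1v\Big)+\frac1{2|m|}\int_0^1|v|^2\Big),&m<0.
\end{cases}
\]
The first expression is a supremum of convex functions of $m$. The second is the infimum over $v$ of a jointly convex function of $(v,m)$. So $\log\|Y\|_m$ is convex on each half-line. It extends analytically through $m=0$, and is therefore convex on $\mathbb R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{mom}]
We drop the index $n$. Let $K$ be the covariance of $R$, and write $Q_\gamma=Q[\gamma R]$ and $Z_\gamma=Z[\gamma R]$. For $\theta,\gamma\in(0,1)$ and $A\subset T$, put
\[
Y_{\theta,\gamma}(t,A)=\int_Ae^{\theta\gamma K(t,s)}Q_\gamma(s)\,\lambda(\mathrm ds).
\]
By the Cameron--Martin formula, for every function $\Psi\ge0$,
\begin{equation}\label{CM}
\E\big(Q_\theta(t)\,\Psi(Z_\gamma(A))\big)=\E\,\Psi\big(Y_{\theta,\gamma}(t,A)\big).
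\end{equation}

We say that an estimate holds \emph{on large sets} if, for every $\varepsilon>0$, it holds for some sets $G=G_n$ of measure at least $1-\varepsilon$, with a constant $C$ independent of $n$. Each estimate below remains true when $G$ is made smaller. So finitely many of them can be imposed at once.

For $p>1$, call $(\gamma,p)$ \emph{admissible} if $\E Z_\gamma(G)^p\le C$ on large sets. By \eqref{CM}, this moment equals $\int_G\E\,Y_{\gamma,\gamma}(t,G)^{p-1}\lambda(\mathrm dt)$. By Markov's inequality, admissibility is thus equivalent to the following estimate on large sets:
\begin{equation}\label{adm}
\E\,Y_{\gamma,\gamma}(t,G)^{p-1}\le C\qquad(t\in G).
\end{equation}
This is the conclusion of the proposition. Note that \eqref{adm} and \eqref{CM} imply
\begin{equation}\label{sub}
\E Z_\gamma(S)^p\le C\lambda(S)\qquad(S\subset G).
\end{equation}
Admissibility is preserved when $p$ decreases. By Proposition~\ref{comp}, it is also preserved when $\gamma$ decreases.

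For $t\in G$ and integers $j\ge1$, let $S_j=\{s\in G:K(t,s)\ge j\}$. All estimates on $S_j$ are meant uniformly in $t\in G$ and $j\ge1$, and we ignore the sets $S_j$ of measure zero. Clearly
\begin{equation}\label{shell}
Z_\gamma(S_j)\le e^{-\theta\gamma j}\,Y_{\theta,\gamma}(t,G).
\end{equation}

\smallskip
\emph{Step 1: two criteria for admissibility.}
We have
\[
Y_{\gamma,\gamma}(t,G)\le e^{\gamma^2}Z_\gamma(G)+\sum_{j\ge1}e^{\gamma^2(j+1)}Z_\gamma(S_j).
\]
Let $q>0$. By the subadditivity of $x^q$ if $q\le1$, and by Minkowski's inequality if $q>1$, the pair $(\gamma,1+q)$ is admissible as soon as, on large sets,
\begin{equation}\label{crit}
\|Z_\gamma(G)\|_q\le C\quad\text{and}\quad\|Z_\gamma(S_j)\|_q\le Ce^{-\chi j}\quad\text{for some }\chi>\gamma^2 .
\end{equation}
The first bound is automatic when $q\le1$.

Now let $\kappa\ge0$ and $m<1$, $m\ne0$. Suppose that, on large sets,
\begin{align}
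\lambda(S_j)&\le Ce^{-\kappa j},\label{A}\\
\|Y_{\theta,\gamma}(t,G)\|_m&\le C\qquad(t\in G).\label{B}
\end{align}
Let $\max(m,0)<q\le1$. By Lemma~\ref{chen} and \eqref{shell},
\[
\|Z_\gamma(S_j)\|_q\le\|Z_\gamma(S_j)\|_m^{\frac{1-q}{1-m}}\,\lambda(S_j)^{\frac{q-m}{1-m}}
\le C\exp\Big(-j\,\frac{(1-q)\theta\gamma+(q-m)\kappa}{1-m}\Big).
\]
Hence $(\gamma,1+q)$ is admissible provided that
\begin{equation}\label{cond}
(1-q)\theta\gamma+(q-m)\kappa>(1-m)\gamma^2 .
\end{equation}

\smallskip
\emph{Step 2: for each $\gamma\in(0,1)$, some $p>1$ is admissible.}
Fix $\theta\in(\gamma,1)$. By \eqref{CM},
\[
\int_T\PP\big(Y_{\theta,\gamma}(t,T)>L\big)\lambda(\mathrm dt)=\E\big(Z_\theta(T)\one_{\{Z_\gamma(T)>L\}}\big).
\]
We have $\PP(Z_\gamma(T)>L)\le1/L$, and $Z_\theta(T)$ is uniformly integrable. So the right-hand side tends to $0$ as $L\to\infty$, uniformly in $n$. On large sets, therefore, $\PP(Y_{\theta,\gamma}(t,G)\le C)\ge1/2$ for all $t\in G$.

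For every $m<0$ this gives $\|Y_{\theta,\gamma}(t,G)\|_m\le2^{1/|m|}C$, which is \eqref{B}. The bound \eqref{A} is trivial for $\kappa=0$. Since $\theta>\gamma$, condition \eqref{cond} holds when $m<0$ and $q>0$ are close enough to $0$.

\smallskip
\emph{Step 3: \eqref{A} holds for every $\kappa<1/2$.}
Let $(\gamma,p)$ be admissible, with $p=1+q\le2$. On large sets, \eqref{adm} and \eqref{shell} give $\|Z_\gamma(S_j)\|_q\le Ce^{-\gamma^2j}$, and \eqref{sub} gives $\|Z_\gamma(S_j)\|_p\le C\lambda(S_j)^{1/p}$. Since $1=q\cdot q+(1-q)p$, Lemma~\ref{chen} yields
\[
\lambda(S_j)=\|Z_\gamma(S_j)\|_1\le Ce^{-q\gamma^2j}\,\lambda(S_j)^{(1-q)/p}.
\]
As $1-(1-q)/p=2q/p$, we get $\lambda(S_j)\le Ce^{-p\gamma^2j/2}$. By Step 2, $\gamma$ can be taken arbitrarily close to $1$, which proves the claim.

In particular, \eqref{crit} with $q=1$ shows that $(\gamma,2)$ is admissible whenever $\gamma^2<1/2$.

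\smallskip
\emph{Step 4: the case $\gamma^2\ge1/2$.}
Let $\pi(\gamma)$ be the supremum of those $p\in(1,2]$ for which $(\gamma,p)$ is admissible. We claim that
\begin{equation}\label{rec}
\pi(\gamma)\ge\min\big\{\gamma^{-2},\ (2\theta/\gamma-1)\,\pi(\theta)\big\}\qquad(2^{-1/2}\le\gamma<\theta<1).
\end{equation}
Write $\pi_0=\pi(\theta)$ and $\pi_1=\pi(\gamma)$, and assume that $\pi_1<\gamma^{-2}$. Then $1<\pi_0\le\pi_1<2$. Take $p_0\in(1,\pi_0)$ and $p_1\in(1,\pi_1)$, and put $m=p_1/p_0'$. By \eqref{CM} and H\"older's inequality, on large sets,
\[
\int_G\E\,Y_{\theta,\gamma}(t,G)^m\lambda(\mathrm dt)=\E\big(Z_\theta(G)Z_\gamma(G)^m\big)\le\|Z_\theta(G)\|_{p_0}\|Z_\gamma(G)\|_{p_1}^m\le C .
\]
By Markov's inequality, \eqref{B} holds for this $m$.

Thus \eqref{B} holds for values of $m$ increasing to $m_*=\pi_1/\pi_0'$, and \eqref{A} holds for values of $\kappa$ increasing to $1/2$. Put $q_*=\pi_1-1<1$, so that $q_*-m_*=\pi_1/\pi_0-1\ge0$. No pair $(\gamma,1+q)$ with $q>q_*$ is admissible. By continuity, \eqref{cond} must therefore fail at $(q,m,\kappa)=(q_*,m_*,1/2)$. This means that
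\[
(2-\pi_1)\,\gamma(\theta-\gamma)\le\Big(\frac{\pi_1}{\pi_0}-1\Big)\Big(\gamma^2-\frac12\Big).
\]
Since $(2-\pi_1)\gamma^2>2\gamma^2-1\ge0$, the left-hand side is strictly larger than $(2\gamma^2-1)(\theta/\gamma-1)$. It follows that $\gamma^2>1/2$ and $\pi_1/\pi_0-1\ge2(\theta/\gamma-1)$. This proves \eqref{rec}.

Now fix $\gamma\in[2^{-1/2},1)$ and an integer $N\ge1$. Put $\gamma_i=\gamma^{i/N}$ and $1+\delta=\gamma^{-1/N}$. We have $(1+2\delta)^{i-1}\le\gamma_i^{-2}$. So \eqref{rec} gives, by induction, $\pi(\gamma_i)\ge(1+2\delta)^{i-1}$ for $1\le i\le N$. Letting $N\to\infty$, we obtain $\pi(\gamma)\ge\gamma^{-2}$.

\smallskip
\emph{Step 5: the case $\gamma^2<1/2$.}
Let $\pi$ now be the supremum of all $p$ for which $(\gamma,p)$ is admissible. By Step 3, $\pi\ge2$. Suppose that $\pi<\gamma^{-2}$. Take an admissible $p_1\ge2$ and $q\in(\pi-1,p_1)$. Then $\|Z_\gamma(G)\|_q\le C$ on large sets. By Lemma~\ref{chen}, \eqref{sub} and Step 3,
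\[
\|Z_\gamma(S_j)\|_q\le\lambda(S_j)^{\frac{p_1-q}{p_1-1}}\,\|Z_\gamma(S_j)\|_{p_1}^{\frac{q-1}{p_1-1}}
\le C\lambda(S_j)^{\frac{p_1+1-q}{p_1}}\le Ce^{-\chi j},\qquad\chi=\kappa\,\frac{p_1+1-q}{p_1}.
\]
As $(p_1,q,\kappa)$ approaches $(\pi,\pi-1,1/2)$, the exponent $\chi$ approaches $1/\pi>\gamma^2$. So \eqref{crit} makes $(\gamma,1+q)$ admissible for some $q>\pi-1$, a contradiction. Hence $\pi\ge\gamma^{-2}$, and the proposition is proved.
\end{proof}

\section{Proofs of Theorem~\ref{phase} and Corollary~\ref{zeros}}\label{sec4}

\begin{proof}[Proof of Theorem~\ref{phase}(1)]
We may assume that $(\alpha,\beta)\ne(0,0)$. Write $\sum c_jR_n(t_j)=x+iy$, with $x$ and $y$ real. For the sequence \eqref{family}, a direct computation gives
\[
\Big[\sum c_j\Xi_n(t_j)\Big]_p=\big((p-1)\alpha^2+\beta^2\big)\E x^2+\big(\alpha^2+(p-1)\beta^2\big)\E y^2+2(2-p)\varrho\alpha\beta\,\E(xy).
\]
We have $p-1\le1/(p-1)$ and $2|\E(xy)|\le[x+iy]_p/\sqrt{p-1}$. So the right-hand side is at most $(\Delta_p/p)\,[x+iy]_p$. In other words,
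\begin{equation}\label{domfam}
\Xi_n\preceq_p\gamma R_n\qquad\text{whenever }p\gamma^2\ge\Delta_p .
\end{equation}
Apply Theorem~\ref{main} with $p\gamma^2=\Delta_p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{phase}(2)]
Each point of $\mathcal D_1$ is the center of a closed disc $D$ on which \eqref{domfam} holds for a single pair $(p,\gamma)$ with $p\gamma^2<1$. Let $H_n(z)$ be the H\"older seminorm of \eqref{H} for the sequence $(zR_n)$. The constant in \eqref{H} is uniform in $z\in D$. So $\int_{\partial D}\sup_nH_n(w)\,|\mathrm dw|$ is almost surely finite.

The functions $z\mapsto Z[zR_n](A)$ are entire. Cauchy's formula then bounds $H_n(z)$ uniformly in $n$ and in $z$ in any smaller concentric disc. It follows that the functions $(z,t)\mapsto Z[zR_n](G\cap[0,t])$ are almost surely locally equicontinuous. They converge almost surely on a countable dense set, and hence locally uniformly. For a fixed $f$, argue in the same way with $|Z[zR_n](f)|$ in place of $H_n(z)$.
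\end{proof}

\begin{proof}[Proof of Theorem~\ref{phase}(3)]
Let $c\in(0,1)$ and let $\Xi_n^*$ be an independent copy of $\Xi_n$. Then
\begin{equation}\label{mehler}
Z[c\,\Xi_n](A)=\E\big(Z[c\,\Xi_n+\sqrt{1-c^2}\,\Xi_n^*](A)\bigm|\Xi_n\big).
\end{equation}
So boundedness in $L^1$ and uniform integrability both pass from $(\Xi_n)$ to $(c\,\Xi_n)$. In case (a) we may therefore assume that $\alpha^2+\beta^2<1$. In case (b) we may assume that $|\beta|\le h$. Indeed, otherwise $p\alpha^2+p'\beta^2\ge(|\alpha|+|\beta|)^2>1$ for all $p$, and (a) holds. Thus $\alpha^2+\beta^2<1$ and $\beta\ne0$ in both cases.

\smallskip
\emph{The construction.}
Fix $\omega\in[0,1)$, $V\in(0,2\log2)$, $\sigma>0$ and an integer $k\ge1$. Put
\[
\sigma_0^2=(1-\omega)V,\qquad N=\Big\lfloor\frac{k\,\omega V}{e^{\sigma^2}-1}\Big\rfloor .
\]
On $T_0=(\mathbb Z/k\mathbb Z)^N$, consider the field $Y(x)=\sigma_0g_0+\sigma\sum_{j\le N}g_{j,x_j}$, where the $g$'s are independent standard Gaussian variables. Let $Y^w$ be independent copies of $Y$, indexed by the nonempty binary words $w$.

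Let $T$ be the compact group $(\mathbb Z/2\mathbb Z\times T_0)^{\mathbb N}$ with its Haar measure. Expansions in base $2k^N$ identify it with $[0,1]$ and the Lebesgue measure. For $t=(w_i,x_i)_{i\ge1}$, set
\[
R_n(t)=\sum_{i\le n}Y^{w_1\cdots w_i}(x_i).
\]
The covariances of these fields are nonnegative and invariant under the translations of $T$. Averaging over translations gives $\lambda(A)\,\E|Z[\Xi_n](T)|\le\E|Z[\Xi_n](A)|$. It is thus enough to treat $A=T$.

Integrating over the $x_i$ first, we find a dyadic cascade:
\[
Z[\Xi_n](T)=\sum_{|w|=n}L_w,\qquad L_w=2^{-n}\prod_{i\le n}W_{w_1\cdots w_i}.
\]
The $W_w$ are independent copies of
\[
W=\xi(\sigma_0)\prod_{j\le N}\Big(\frac1k\sum_{l\le k}\xi_{j,l}(\sigma)\Big).
\]
Here all the variables $\xi$ are independent, and $\xi(\sigma)$ and the $\xi_{j,l}(\sigma)$ are distributed as
\[
\exp\Big(\sigma(\alpha g+i\beta\tilde g)-\tfrac{\sigma^2}2(\alpha^2-\beta^2+2i\varrho\alpha\beta)\Big),
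\]
where $g,\tilde g$ are standard Gaussian variables with correlation $\varrho$. Let $W^+$ denote the weight $W$ obtained for $(\alpha,\beta)=(1,0)$.

\smallskip
\emph{Moments of the weights.}
Let $A_1$ and $A_2$ be the variances of the real and imaginary parts of $\xi(\sigma)$. Computing $\E|\xi(\sigma)|^2$ and $\E\,\xi(\sigma)^2$ gives $A_1+A_2=e^{(\alpha^2+\beta^2)\sigma^2}-1$ and
\begin{equation}\label{A2}
A_2=\tfrac12e^{\alpha^2\sigma^2}\big(e^{\beta^2\sigma^2}-e^{-\beta^2\sigma^2}\cos(2\varrho\alpha\beta\sigma^2)\big)\ge e^{\alpha^2\sigma^2}\sin^2(\varrho\alpha\beta\sigma^2).
\end{equation}
Each factor in the product defining $W$ has the form $1+u$, with $\E u=0$ and $\E|u|^3=O(k^{-3/2})$. Uniformly in $p\in[0,2]$ and $u\in\mathbb C$,
\[
|1+u|^p=1+p\Re u+\tfrac p2\big((p-1)(\Re u)^2+(\Im u)^2\big)+O(|u|^3).
\]
Also $(1+u)\log(1+u)=u+u^2/2+O(|u|^3)$ for real $u\ge-1$. Hence, as $k\to\infty$,
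\[
\E(W^+\log W^+)\to\frac V2,\qquad\log\E|W|^p\to\frac{pV}2\big((p-1)a_1+a_2\big),
\]
the second limit being uniform in $p\in[0,2]$. Here
\[
a_1=(1-\omega)\alpha^2+\frac{\omega A_1}{e^{\sigma^2}-1}\le1,\qquad a_2=(1-\omega)\beta^2+\frac{\omega A_2}{e^{\sigma^2}-1}>0 .
\]

\smallskip
\emph{Choice of the parameters.}
We claim that $\omega$ and $\sigma$ can be chosen so that
\begin{equation}\label{goal}
pa_1+p'a_2>1\qquad\text{for all }p\in(1,2].
\end{equation}
In case (a), take $\omega=0$. In case (b), take $\omega=h$ and $\sigma^2=1/h$. Then $\sqrt{a_1}\ge(1-h)^{3/2}\ge1-3h/2$. Moreover $|\varrho\alpha\beta\sigma^2|\le1$, we have $\sin x\ge5x/6$ on $[0,1]$, and $(\alpha^2-1)\sigma^2\ge-2$. So \eqref{A2} gives
\[
\sqrt{a_2}\ge\sqrt h\cdot e^{-1}\cdot\frac56\cdot\frac{|\varrho\alpha\beta|}h\ge0.3\,\frac{|\varrho\beta|}{\sqrt h}\ge1.8\,h .
\]
Thus $pa_1+p'a_2\ge(\sqrt{a_1}+\sqrt{a_2})^2>1$, which proves \eqref{goal}.

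Consider the polynomial $P(p)=(1-p)(1-pa_1)+pa_2$. It is positive on $[0,1]$ because $a_1\le1$ and $a_2>0$. On $(1,2]$ it equals $(p-1)(pa_1+p'a_2-1)$, which is positive by \eqref{goal}. Set
\[
\psi(p)=\log\big(2^{1-p}\,\E|W|^p\big).
\]
Letting $k\to\infty$ and then $V\uparrow2\log2$, we see that $\psi$ tends to $P\log2$ uniformly on $[0,2]$. We can therefore fix $V$ and $k$ such that
\[
\E(W^+\log W^+)<\log2\qquad\text{and}\qquad\min_{[0,2]}\psi>0 .
\]
By the theorem of Kahane and Peyri\`ere \cite{KP}, the first inequality makes $Z[R_n](T)$ uniformly integrable. By \eqref{mehler}, $(R_n)$ is subcritical.

\smallskip
\emph{Divergence.}
We show that $\Sigma_n=\sum_{|w|=n}|L_w|^2$ tends to infinity with positive probability. There are two cases.

If $2\psi'(2)<\psi(2)$, the cascade with weights $|W|^2/\E|W|^2$ satisfies the Kahane--Peyri\`ere condition. So $e^{-n\psi(2)}\Sigma_n$ has a nonzero limit with positive probability, and we know that $\psi(2)>0$.

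Otherwise, convexity of $\psi$ makes $\psi(p)/p$ nondecreasing on $[2,\infty)$, so that $\inf_{p>0}\psi(p)/p>0$. By the Hammersley--Kingman--Biggins theorem \cite{Big76}, this infimum is the almost sure limit of $n^{-1}\log\max_{|w|=n}|L_w|$. So $\Sigma_n\to\infty$ in this case too.

Finally,
\[
Z[\Xi_{n+1}](T)-Z[\Xi_n](T)=\sum_{|w|=n}L_wD_w,\qquad D_w=\tfrac12(W_{w0}+W_{w1})-1.
\]
The $D_w$ with $|w|=n$ are centered, independent, identically distributed, and independent of the $L_w$. They are not almost surely zero, since $\psi(2)>0$. The Marcinkiewicz--Zygmund inequality and Jensen's inequality, applied conditionally on the $L_w$, give
\[
\E\Big|\sum_wL_wD_w\Big|\ge c\,\E\Big(\sum_w|L_w|^2|D_w|^2\Big)^{1/2}\ge c\,\E|D_0|\;\E\,\Sigma_n^{1/2},
\]
with $c>0$ absolute. The right-hand side tends to infinity by Fatou's lemma. So $Z[\Xi_n](T)$ is unbounded in $L^1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{zeros}]
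Let $p\gamma^2<1$. Proposition~\ref{mom} provides sets $G_n$ of measure at least $1/2$ such that $\|Z[\gamma R_n](G_n)\|_p\le C$. Averaging over the translates of $G_n$ gives $\|Z[\gamma R_n](T_n)\|_p\le2C$.

By \eqref{domfam} and Proposition~\ref{comp}, $\E|Z[zR_n](T_n)|$ is then bounded in $n$, locally uniformly in $z\in\mathcal D_1$. By Cauchy's formula and Montel's theorem, the laws of the functions $z\mapsto Z[zR_n](T_n)$ are tight in the space of holomorphic functions on $\mathcal D_1$. Any limit in law equals $1$ almost surely at the rational points of $(0,1)$. Since $\mathcal D_1$ is connected, it equals $1$ everywhere.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AJKS} K.~Astala, P.~Jones, A.~Kupiainen and E.~Saksman, Random conformal weldings, \emph{Acta Math.} \textbf{207} (2011).

\bibitem{AC} A.~Auffinger and W.-K.~Chen, The Parisi formula has a unique minimizer, \emph{Comm. Math. Phys.} \textbf{335} (2015).

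\bibitem{BJM1} J.~Barral, X.~Jin and B.~Mandelbrot, Uniform convergence for complex $[0,1]$-martingales, \emph{Ann. Appl. Probab.} \textbf{20} (2010), 1205--1218.

\bibitem{BJM2} J.~Barral, X.~Jin and B.~Mandelbrot, Convergence of complex multiplicative cascades, \emph{Ann. Appl. Probab.} \textbf{20} (2010), 1219--1252.

\bibitem{BHLLR} F.~Bencs, B.~Huang, D.~Z.~Lee, K.~Liu and G.~Regts, On zeros and algorithms for disordered systems: mean-field spin glasses, preprint (2025).

\bibitem{Big76} J.~D.~Biggins, The first- and last-birth problems for a multitype age-dependent branching process, \emph{Adv. Appl. Probab.} \textbf{8} (1976).

\bibitem{Big92} J.~D.~Biggins, Uniform convergence of martingales in the branching random walk, \emph{Ann. Probab.} \textbf{20} (1992).

\bibitem{Bor} C.~Borell, Diffusion equations and geometric inequalities, \emph{Potential Anal.} \textbf{12} (2000).

\bibitem{BD} M.~Bou\'e and P.~Dupuis, A variational representation for certain functionals of Brownian motion, \emph{Ann. Probab.} \textbf{26} (1998).

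\bibitem{Chen19} W.-K.~Chen, Phase transition in the spiked random tensor with Rademacher prior, \emph{Ann. Statist.} \textbf{47} (2019).

\bibitem{Chen23} W.-K.~Chen, A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses, preprint (2023).

\bibitem{DES} B.~Derrida, M.~R.~Evans and E.~R.~Speer, Mean field theory of directed polymers with random complex weights, \emph{Comm. Math. Phys.} \textbf{156} (1993).

\bibitem{Epp} J.~B.~Epperson, The hypercontractive approach to exactly bounding an operator with complex Gaussian kernel, \emph{J. Funct. Anal.} \textbf{87} (1989).

\bibitem{Jan} S.~Janson, On complex hypercontractivity, \emph{J. Funct. Anal.} \textbf{151} (1997).

\bibitem{Jego} A.~Jego, Derivatives of Gaussian multiplicative chaos, arXiv:2601.19614.

\bibitem{Junk} S.~Junk, New characterization of the weak disorder phase of directed polymers in bounded random environments, \emph{Comm. Math. Phys.} \textbf{389} (2022).

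\bibitem{JSV} J.~Junnila, E.~Saksman and L.~Viitasaari, On the regularity of complex multiplicative chaos, arXiv:1905.12027.

\bibitem{JSW} J.~Junnila, E.~Saksman and C.~Webb, Decompositions of log-correlated fields with applications, \emph{Ann. Appl. Probab.} \textbf{29} (2019).

\bibitem{K85} J.-P.~Kahane, Sur le chaos multiplicatif, \emph{Ann. Sci. Math. Qu\'ebec} \textbf{9} (1985).

\bibitem{K87} J.-P.~Kahane, Positive martingales and random measures, \emph{Chinese Ann. Math. Ser. B} \textbf{8} (1987).

\bibitem{KP} J.-P.~Kahane and J.~Peyri\`ere, Sur certaines martingales de Beno\^{\i}t Mandelbrot, \emph{Adv. Math.} \textbf{22} (1976).

\bibitem{Lac22} H.~Lacoin, A universality result for subcritical complex Gaussian multiplicative chaos, \emph{Ann. Appl. Probab.} \textbf{32} (2022).

\bibitem{Lac24} H.~Lacoin, Convergence for complex Gaussian multiplicative chaos on phase boundaries, arXiv:2301.05274.

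\bibitem{LRV} H.~Lacoin, R.~Rhodes and V.~Vargas, Complex Gaussian multiplicative chaos, \emph{Comm. Math. Phys.} \textbf{337} (2015).

\bibitem{Lieb} E.~H.~Lieb, Gaussian kernels have only Gaussian maximizers, \emph{Invent. Math.} \textbf{102} (1990).

\bibitem{M72} B.~Mandelbrot, Possible refinement of the lognormal hypothesis concerning the distribution of energy dissipation in intermittent turbulence, in \emph{Statistical Models and Turbulence}, Lecture Notes in Physics \textbf{12}, Springer (1972).

\bibitem{M74} B.~Mandelbrot, Intermittent turbulence in self-similar cascades: divergence of high moments and dimension of the carrier, \emph{J. Fluid Mech.} \textbf{62} (1974).

\bibitem{Nel} E.~Nelson, The free Markoff field, \emph{J. Funct. Anal.} \textbf{12} (1973).

\bibitem{Sha} A.~Shamov, On Gaussian multiplicative chaos, \emph{J. Funct. Anal.} \textbf{270} (2016).

\bibitem{Wei} F.~B.~Weissler, Two-point inequalities, the Hermite semigroup, and the Gauss--Weierstrass semigroup, \emph{J. Funct. Anal.} \textbf{32} (1979).

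\end{thebibliography}

\end{document}
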